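\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Exact $t^{1/3}$ Asymptotics for the Diffusivity of Finite-Range Asymmetric Exclusion Processes on $\mathbb Z$}
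\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotetext[1]{{\em Key words and phrases.} asymmetric exclusion process, superdiffusivity, KPZ universality.

{\em MSC}: 60K35, 82C22.}

\begin{abstract}
For every finite-range exclusion process on $\Z$ with non-zero drift, in equilibrium at any density, we prove that the diffusivity satisfies $D(t)\sim Ct^{1/3}$, with the constant predicted by KPZ scaling theory. We also show that the rescaled two-point function converges weakly to the Pr\"ahofer--Spohn scaling function and that the height function has Baik--Rains fluctuations. No smallness or integrability assumption is made on the jump law. The proof expands the resolvent around that of the totally asymmetric simple exclusion process. A queueing operator which commutes with the latter is used to show that every correction term vanishes in the limit.
\end{abstract}

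\section{Introduction}

Fix a probability $p(\cdot)$ on $\Z\setminus\{0\}$, supported in $[-r_0,r_0]$, with drift
\[
b=\sum_z zp(z)\neq0,
\]
and let $\kappa$ be the greatest common divisor of its support. The asymmetric exclusion process (AEP) with jump law $p(\cdot)$ is the Markov process on $\{0,1\}^\Z$ generated by
\begin{equation}
L=\sum_{x,z}p(z)L_{x,x+z},\qquad L_{x,y}f(\eta)=\eta_x(1-\eta_y)\big(f(\eta^{x,y})-f(\eta)\big),
\end{equation}
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged. The case $p(1)=1$ is the totally asymmetric simple exclusion process (TASEP). We always start from the invariant Bernoulli measure $\pi_\rho$, $0<\rho<1$, and write
\[
\chi=\rho(1-\rho),\qquad v=(1-2\rho)b,\qquad \hat\eta_x=\chi^{-1/2}(\eta_x-\rho).
\]

The two-point function and the diffusivity are
\begin{equation}
S(x,t)=E[(\eta_x(t)-\rho)(\eta_0(0)-\rho)],\qquad D(t)=\frac1{\chi t}\sum_x(x-vt)^2S(x,t).
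\end{equation}
By the basic coupling, $\chi^{-1}S(\cdot,t)$ is the law of the position $X(t)$ of a second class particle started at the origin. Its mean is $vt$ and its variance is $tD(t)$. Van Beijeren, Kutner and Spohn \cite{BKS} predicted that $S$ spreads on the scale $t^{2/3}$, and hence that
\begin{equation}\label{conj}
D(t)\sim Ct^{1/3},\qquad t\to\infty .
\end{equation}

The diffusivity is connected to the resolvent of $L$ by the Green--Kubo formula \cite{LOY,QV1}. Let $w=\sum_zzp(z)\hat\eta_0\hat\eta_z$ and $\lla\phi,\psi\rra=\sum_xE[\phi\,\tau_x\psi]$, where $\tau_x$ is the shift. Then
\begin{equation}\label{GK}
tD(t)=t\sum_zz^2p(z)+V(t),\qquad V(t)=2\chi\int_0^t\!\int_0^s\lla w,e^{uL}w\rra\,du\,ds,
\end{equation}
and therefore
\begin{equation}\label{GKL}
\int_0^\infty e^{-\lambda t}V(t)\,dt=2\chi\lambda^{-2}\lla w,(\lambda-L)^{-1}w\rra .
\end{equation}

Superdiffusivity was first obtained from (\ref{GKL}) in \cite{LQSY}. Quastel and Valk\'o \cite{QV1}, building on Sethuraman \cite{S}, compared the resolvents of AEP and TASEP up to multiplicative constants, and deduced that $\int_0^\infty e^{-\lambda t}tD(t)dt\ge c\lambda^{-7/3}$. Bal\'azs and Sepp\"al\"ainen \cite{BS} then proved that $D(t)$ is of order $t^{1/3}$ for nearest neighbor jumps. Using this, Quastel and Valk\'o \cite{QV2} showed that for every AEP
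\begin{equation}\label{upper}
D(t)\le Ct^{1/3},\qquad t\ge1 .
\end{equation}
To our knowledge these are still the best results on $D(t)$ for a general jump law. See the introduction of \cite{Mo}, where sharp asymptotics are obtained in two dimensions.

We next state what we need about TASEP. For any AEP define the height function by $h_t(x)-h_t(x-1)=1-2\eta_x(t)$, with $h_t(0)$ equal to twice the net number of particles that have passed from $(-\infty,0]$ to $[1,\infty)$ by time $t$. Put $\bar h=h-Eh$ and
\begin{equation}
\sigma(t)=2(\kappa\chi b^2t^2)^{1/3}.
\end{equation}
Let $F^{BR}_y$, $y\in\R$, be the Baik--Rains distribution functions \cite{BR}, normalized as in \cite{BFP}. Ferrari and Spohn \cite{FS} proved that for TASEP
\begin{equation}\label{BR}
\lim_{t\to\infty}P\Big(\bar h_t(\lfloor vt+y\sigma(t)\rfloor)\ge-2s\chi^{2/3}(bt)^{1/3}\Big)=F_y^{BR}(s).
\end{equation}
The scaling function of Pr\"ahofer and Spohn \cite{PS} is the even probability density
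\[
\Phi(y)=\frac14\frac{d^2}{dy^2}\int s^2\,dF^{BR}_y(s),\qquad\text{with}\qquad m_2=\int y^2\Phi(y)\,dy=0.5105\ldots
\]
Baik, Ferrari and P\'ech\'e \cite{BFP} proved that for TASEP the law of $(X(t)-vt)/\sigma(t)$ converges to $\Phi(y)dy$ when tested against smooth functions of compact support. By \cite{BS} its absolute moments of order $1\le m<3$ stay bounded. Hence
\begin{equation}\label{tasep}
D^{TASEP}(t)\sim4m_2\chi^{2/3}t^{1/3}.
\end{equation}

Our main result is (\ref{conj}) for every jump law.

\begin{theorem}\label{thmD}
For every finite-range exclusion process on $\Z$ with drift $b\ne0$, and every $\rho\in(0,1)$,
\[
\lim_{t\to\infty}t^{-1/3}D(t)=4m_2\,(\kappa\chi b^2)^{2/3}.
\]
\end{theorem}

The same comparison gives the scaling form of the two-point function.

\begin{theorem}\label{thmS}
Under the same assumptions, $(X(t)-vt)/\sigma(t)$ converges in distribution to $\Phi(y)dy$.
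\end{theorem}

It also identifies the joint fluctuations of the height function.

\begin{theorem}\label{thmH}
Suppose that $b>0$ and $\kappa=1$, and let
\[
\mathfrak h_n(\tau,y)=n^{-1/3}\,\bar h_{\tau n/b}\big(\lfloor(1-2\rho)\tau n+yn^{2/3}\rfloor\big).
\]
For any finite collection of $\tau_j\ge0$ and $y_j,\theta_j\in\R$,
\[
\lim_{n\to\infty}\Big(E\,e^{i\sum_j\theta_j\mathfrak h_n(\tau_j,y_j)}-E^{TASEP}e^{i\sum_j\theta_j\mathfrak h_n(\tau_j,y_j)}\Big)=0 .
\]
In particular (\ref{BR}) holds for the AEP.
\end{theorem}

Here is the idea of the proof. Normalize $b=1$ and let $L_0$ be the generator of TASEP. The difference $M=L-L_0$ has no drift, so it is bounded by the Dirichlet form. This sector condition goes back to Varadhan \cite{V} and underlies \cite{S,QV1}. By itself it only shows that the effect of $M$ is at most of the same order as the main term. The additional observation is that $M$ always appears between a function which varies slowly under $L_0$ and one which varies slowly under $L_0^*$. Roughly, the first is sensitive to a jump only at the bottom of a deep valley of the height function, and the second only at the top of a high peak. Their gradients are therefore almost orthogonal, and remain so after a local operator is applied (Proposition \ref{orth}). This makes each term of the expansion of the resolvent of $L_0+\theta M$ in powers of $\theta$ small. Analyticity in $\theta$ then takes us to $\theta=1$.

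\medskip
{\it Remarks.} 1. If $\kappa>1$, the process consists of independent copies, on the cosets of $\kappa\Z$, of the AEP with jump law $p(\kappa\,\cdot)$ and drift $b/\kappa$. A reflection changes the sign of $b$, and a time change multiplies $p(\cdot)$ by a constant. So in the proofs we assume that $\kappa=1$ and $b=1$, and no longer require $\sum_zp(z)=1$.

2. For nearest neighbor jumps such limit theorems are accessible by integrable methods; see \cite{A,ACH}, and \cite{LS} for tail bounds. Quastel and Sarkar \cite{QS} introduced a comparison of the transition probabilities of AEP and TASEP by energy estimates, aimed at convergence to the KPZ fixed point \cite{MQR} around density $1/2$. Their result was originally stated for general finite-range laws, and in that form it overlaps with Theorems \ref{thmS} and \ref{thmH}. The form quoted in the current version of \cite{DZ} is restricted to a regime in which the process is a perturbation of TASEP. We use no result from \cite{QS}.

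3. By Theorem \ref{thmH}, limit theorems for finite-dimensional distributions of the stationary TASEP height, such as convergence to the KPZ fixed point with Brownian initial data, carry over to AEP. We do not treat non-stationary initial data or pointwise asymptotics of $S(x,t)$, and we obtain no rate of convergence.

\section{Comparison of resolvents}\label{sec:comp}

We work on the ring $\Z_N$ with $N$ large, and return to $\Z$ only in Section \ref{sec:lim}. Functions are complex valued, and $\la\cdot,\cdot\ra$, $\|\cdot\|$ and adjoints refer to $L^2(\pi_\rho)$. Thus $L_0^*$ generates TASEP with jumps to the left. We write $R_\lambda=(\lambda-L_0)^{-1}$, $\eta^x=\eta^{x,x+1}$, $\eta(I)=\sum_{x\in I}\eta_x$ and $|\eta|=\eta(\Z_N)$. Constants $c,C$ may depend on $p(\cdot)$, $\rho$ and other fixed parameters, but not on $N$. A quantity is {\it negligible} if it is $O(N^{-A})$ for every $A$.

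Let $\cX=\{(\eta,x):\eta_x=1,\ \eta_{x+1}=0\}$ be the set of possible TASEP jumps. Functions on $\cX$ are called {\it forms}, and are set to zero off $\cX$. Their inner product is $\la g,g'\ra=\sum_{(\eta,x)}\pi_\rho(\eta)\overline{g(\eta,x)}g'(\eta,x)$. The gradient of $F$ is the form $\nabla F(\eta,x)=F(\eta^x)-F(\eta)$. We have
\begin{equation}\label{dir}
\re\la F,-L_0F\ra=\tfrac12\|\nabla F\|^2,\qquad \re\la F,-LF\ra\ge c\|\nabla F\|^2 .
\end{equation}
Indeed, $\re\la F,-LF\ra=\frac14\sum_{x,z}p(z)E|F(\eta^{x,x+z})-F(\eta)|^2$, and since $\kappa=1$ a nearest neighbor exchange is a product of boundedly many exchanges over distances in the support of $p(\cdot)$.

We also use the stronger norm
\[
\|g\|_+^2=\|g\|^2+\sum_{(\eta,x)\in\cX}\ \sum_{y\ne x:\,(\eta,y)\in\cX}\pi_\rho(\eta)\,|g(\eta^y,x)-g(\eta,x)|^2,
\]
and the metric
\[
\dist\big((\eta,x),(\eta',x')\big)=|x-x'|+\max_I|\eta(I)-\eta'(I)|,
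\]
where $I$ runs over the intervals of $\Z_N$. An operator on forms has {\it range} $r$ if its matrix entries vanish between points at distance greater than $r$. Such an operator may change the configuration everywhere, as long as it does not change the height function much.

\begin{lemma}\label{lemM}
There are operators $B$ and $\cM$ on forms, of range at most $C$, such that
\begin{align}
\la G,MF\ra&=\la\nabla G,B\nabla F\ra,& \|B\|&\le C,\label{div}\\
\nabla M&=\cM\nabla,& |\la g',\cM g\ra|&\le C\|g'\|_+\|g\|_+ .\label{curlyM}
\end{align}
In particular $\|\cM\|\le CN$.
\end{lemma}

\begin{proof}
Since $b=1$, we have $M=\sum_yM_y$ with
\[
M_y=\sum_{z>0}\Big(p(z)L_{y,y+z}+p(-z)L_{y+z,y}-(p(z)-p(-z))\sum_{i=0}^{z-1}L_{y+i,y+i+1}\Big).
\]
Let $\Pi_y$ be the average over permutations of the sites of $I_y=[y,y+r_0]$. The operator $M_y$ commutes with multiplication by functions in the image of $\Pi_y$. Moreover $M_y1=0$, and $M_y^*1=0$ because $L_{x,x'}^*1=\eta_{x'}-\eta_x$. Hence
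\begin{equation}\label{loop}
M_y=(1-\Pi_y)M_y(1-\Pi_y).
\end{equation}
Join any two configurations of $I_y$ with the same number of particles by a fixed path of nearest neighbor exchanges inside $I_y$. Telescoping along these paths gives $(1-\Pi_y)F=\cJ_y\nabla F$. Here $\cJ_yg(\eta)$ is a linear combination, with bounded coefficients, of values $g(\zeta,x)$, where $x\in I_y$ and $\zeta$ is a rearrangement of $\eta$ in $I_y$. Then $B=\sum_y\cJ_y^*M_y\cJ_y$ satisfies (\ref{div}).

If $I_y$ is disjoint from $\{x,x+1\}$, then $M_y$ commutes with the exchange at $x$. So $\nabla M=\cM\nabla$ for
\[
\cM g(\eta,x)=\sum_{y:\,I_y\cap\{x,x+1\}=\emptyset}\big(M_yg(\cdot,x)\big)(\eta)+\sum_{y:\,I_y\cap\{x,x+1\}\ne\emptyset}(\nabla M_y\cJ_yg)(\eta,x).
\]
The second sum defines an operator of norm at most $C$. By (\ref{loop}), the first contributes to $|\la g',\cM g\ra|$ at most
\[
C\sum_{x,y:\,I_y\cap\{x,x+1\}=\emptyset}\|(1-\Pi_y)g'(\cdot,x)\|\,\|(1-\Pi_y)g(\cdot,x)\|\le C\|g'\|_+\|g\|_+ .
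\]
The last claim follows from $\|g\|_+^2\le CN\|g\|^2$.
\end{proof}

Pairing a resolvent equation with its solution, we get from (\ref{dir}) and (\ref{div}) that for $\re\lambda>0$
\begin{equation}\label{energy}
\|\nabla R_\lambda f\|^2\le\frac{\|f\|^2}{\re\lambda},\qquad\|\nabla R_\lambda MF\|\le C\|\nabla F\|.
\end{equation}
Also $\|R_\lambda f\|_\infty\le\|f\|_\infty/\re\lambda$ and $\|MF\|_\infty\le CN\|F\|_\infty$. All these bounds hold with $R_\lambda^*$ and $M^*$ in place of $R_\lambda$ and $M$.

The next lemma says that $R_\mu M$ acts locally on gradients if $\mu$ is not too small. It rests on the familiar identification of a particle-hole pair with a second class particle, here for the reversed process; compare \cite{FP,BCS}.

\begin{lemma}\label{lemG}
For $0<\mu\le1$ there is an operator $\cG_\mu$ on forms with $\nabla R_\mu=\cG_\mu\nabla$ and
\begin{equation}\label{Gbounds}
\|\cG_\mu g\|_+\le C\mu^{-2}\|g\|,\qquad\|\cG_\mu\cM g\|_+\le C\mu^{-2}\|g\|_+ .
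\end{equation}
If $a\in(0,1]$ is fixed and $\mu\ge N^{-a}$, then $\cG_\mu$ is the sum of an operator of range $N^{2a}$ and an operator of negligible norm.
\end{lemma}

\begin{proof}
Comparing the jumps available in $\eta$ and in $\eta^x$ gives $\nabla L_0=\cA\nabla$, where
\begin{align*}
\cA g(\eta,x)={}&\sum_{y\ne x:\,(\eta,y)\in\cX}\big(g(\eta^y,x)-g(\eta,x)\big)-g(\eta,x)\\
&+\eta_{x-1}\,g(\eta^x,x-1)+(1-\eta_{x+2})\,g(\eta^x,x+1).
\end{align*}
On the ring, the number $\Gamma(\eta)$ of pairs $10$ equals the number of pairs $01$. It follows that $\cA^*$ generates a Markov chain on $\cX$: every pair $01$ becomes $10$ at rate one, and if this pair overlaps the marked pair $(x,x+1)$, the mark moves to it. So $e^{t\cA}$ has non-negative entries and its column sums are $1$.

For the row sums, note that $\cA1=\eta_{x-1}-\eta_{x+2}=\nabla\Gamma$. The basic coupling does not increase the number of discrepancies, and each discrepancy changes $\Gamma$ by at most one. Thus
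\[
e^{t\cA}1=1+\int_0^t\nabla e^{sL_0}\Gamma\,ds\le1+2t .
\]
By Schur's test $\|e^{t\cA}\|\le(1+2t)^{1/2}$. Hence $\cG_\mu=(\mu-\cA)^{-1}=\int_0^\infty e^{-\mu t}e^{t\cA}dt$ has norm at most $C\mu^{-2}$.

Since $\cA^*1=0$ and $|\cA1|\le1$, expanding the squares in $\|g\|_+^2$ gives
\[
\re\la g,(1-\cA)g\ra\ge\|g\|^2+\tfrac12\big(\|g\|_+^2-\|g\|^2\big)-\tfrac12\la|g|^2,\cA1\ra\ge\tfrac12\|g\|_+^2 .
\]
With (\ref{curlyM}) this proves (\ref{Gbounds}) for $\mu=1$. For general $\mu$ the first bound follows from $\cG_\mu=\cG_1+(1-\mu)\cG_1\cG_\mu$, and then the second from $\cG_\mu=\cG_1+(1-\mu)\cG_\mu\cG_1$.

Suppose that $\mu\ge N^{-a}$. The times $t>N^{3a/2}$ contribute negligibly to $\cG_\mu$. To travel a distance greater than $N^{2a}$, the chain must use some bond, or move its mark, more than $N^{2a}/3$ times. For $t\le N^{3a/2}$ this has negligible probability, uniformly in the starting point. So the corresponding part of $e^{t\cA}$ has negligible column sums, and row sums at most $1+2t$. Its norm is negligible by Schur's test.
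\end{proof}

For $\alpha\in(0,1]$ and $K\ge1$ we measure how slowly a function varies under TASEP by
\begin{equation}
[F]_{\alpha,K}=\|\nabla F\|+N^\alpha\|\nabla L_0F\|+N^{-K}\|F\|_\infty .
\end{equation}
Let $[G]^*_{\alpha,K}$ be defined in the same way with $L_0^*$. The following estimate is the main step, and is proved in Sections \ref{sec:queue}--\ref{sec:rw}.

\begin{prop}\label{orth}
There is $\gamma=\gamma(\alpha,K,\rho)\in(0,\alpha]$ such that for $N$ large, all $F,G$, and all operators $\cB$ of range $N^\gamma$,
\[
|\la\nabla G,\cB\nabla F\ra|\le N^{-\gamma}\,\|\cB\|\,[F]_{\alpha,K}\,[G]^*_{\alpha,K}.
\]
\end{prop}

We apply it to the identity
\begin{equation}\label{resid}
(\lambda-L)^{-1}-R_\lambda=R_\lambda\Sigma_\lambda R_\lambda,\qquad\Sigma_\lambda=M+M(\lambda-L)^{-1}M .
\end{equation}

\begin{prop}\label{comp}
For $\re\lambda>0$ we have $|\la G,\Sigma_\lambda F\ra|\le C\|\nabla F\|\|\nabla G\|$. For each $\alpha$ and $K$ there are $\varepsilon_N\to0$ such that, if $\re\lambda\ge N^{-1}$ and $|\lambda|\le N^{-\alpha}$, then for all $F,G$
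\[
|\la G,\Sigma_\lambda F\ra|\le\varepsilon_N\,[F]_{\alpha,K}\,[G]^*_{\alpha,K}.
\]
\end{prop}

\begin{proof}
By (\ref{dir}) and (\ref{div}), there is a connected complex neighborhood of $[0,1]$, independent of $N$, for $\theta$ in which $\re\la F,-(L_0+\theta M)F\ra\ge c\|\nabla F\|^2$. On this neighborhood
\[
\varphi(\theta)=\big\la G,\big(M+\theta M(\lambda-L_0-\theta M)^{-1}M\big)F\big\ra
\]
is holomorphic and, as in (\ref{energy}), bounded by $C\|\nabla F\|\|\nabla G\|$. Taking $\theta=1$ gives the first claim.

For the second, let $\lambda,F,G$ depend on $N$ in an arbitrary way, subject to the conditions on $\lambda$ and to $[F]_{\alpha,K},[G]^*_{\alpha,K}\le1$. We must show that $\varphi(1)\to0$. By Vitali's theorem it is enough that each Taylor coefficient of $\varphi$ at $0$ tends to zero. These coefficients are
\[
c_n=\la G,(MR_\lambda)^{n-1}MF\ra,\qquad n\ge1 .
\]

Fix $n$ and put $K'=K+3n$. Starting from $\alpha_n=\alpha$, define for $j=n,\dots,1$
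\[
\gamma_j=\gamma(\alpha_j,K',\rho),\qquad\alpha_{j-1}=\gamma_j/(4n),\qquad\mu_j=N^{-\alpha_j}.
\]
Then $\mu_1\ge\dots\ge\mu_n\ge|\lambda|$. We replace the resolvents in $c_n$, one at a time from the right, by $R_{\mu_1},R_{\mu_2},\dots$. This gives
\begin{equation}\label{tele}
c_n=\sum_{j=1}^n\la G_j,MF_{j-1}\ra,
\end{equation}
where $F_0=F$, $F_j=R_{\mu_j}MF_{j-1}$, $G_n=G$, and for $j<n$
\[
G_j=(R_\lambda^*-R_{\mu_j}^*)M^*(R_\lambda^*M^*)^{n-1-j}G .
\]
Since $L_0^*(R_\lambda^*-R_\mu^*)=\bar\lambda R_\lambda^*-\mu R_\mu^*$, the bound (\ref{energy}) gives $\|\nabla G_j\|\le C$ and $\|\nabla L_0^*G_j\|\le C\mu_j$. Also $\|G_j\|_\infty\le N^{K'}$. Therefore $[G_j]^*_{\alpha_j,K'}\le C$, and clearly $[F]_{\alpha_j,K'}\le1$.

Write $\nabla F=\cG_1\nabla(F-L_0F)$. By Lemmas \ref{lemM} and \ref{lemG}, the $j$th term of (\ref{tele}) is
\[
\la\nabla G_j,\cB_j\nabla F\ra-\la\nabla G_j,\cB_j\nabla L_0F\ra,\qquad\cB_j=B(\cG_{\mu_{j-1}}\cM)\cdots(\cG_{\mu_1}\cM)\cG_1 .
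\]
By (\ref{Gbounds}), $\|\cB_j\|\le CN^{2n\alpha_{j-1}}=CN^{\gamma_j/2}$. Each factor of $\cB_j$ has norm at most a power of $N$, so up to a negligible error $\cB_j$ has range $CN^{2\alpha_{j-1}}\le N^{\gamma_j}$. By Proposition \ref{orth} the first inner product is $O(N^{-\gamma_j/2})$. So is the second, because $\|\nabla L_0F\|\le N^{-\alpha}\le N^{-\gamma_j}$. Thus $c_n\to0$.
\end{proof}

We will also need a version at fixed times.

\begin{prop}\label{semi}
Fix $a\in(0,1]$. As $N\to\infty$, $\|e^{tL}f-e^{tL_0}f\|\to0$, uniformly over $0\le t\le N$ and over $f$ with $\|f\|\le1$, $\|f\|_\infty\le N$ and $\|L_0f\|\le N^{-a}$.
\end{prop}

\begin{proof}
It is enough to test against $g$ with $\|g\|\le1$ and $\|g\|_\infty\le N$, since half the difference is such a function. Let $\lambda=N^{-1}+i\omega$. By Fourier inversion,
\begin{equation}\label{inv}
|\la g,e^{tL}f-e^{tL_0}f\ra|\le\int_\R|\la g,(\lambda-L)^{-1}MR_\lambda f\ra|\,d\omega .
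\end{equation}
From (\ref{dir}) we have $\int_0^\infty\|\nabla e^{tL}h\|^2dt\le C\|h\|^2$ for every $h$. By Plancherel's theorem
\begin{equation}\label{planch}
\int_\R\|\nabla(\lambda-L)^{-1}h\|^2d\omega\le C\|h\|^2,
\end{equation}
and the same holds for $L^*$, $L_0$ and $L_0^*$.

Put $\omega_0=N^{-a/2}$. Using $R_\lambda f=\lambda^{-1}(f+R_\lambda L_0f)$ and $\|\nabla f\|^2\le2N^{-a}$, we get
\[
\int_{|\omega|>\omega_0}\|\nabla R_\lambda f\|^2d\omega\le C\big(N^{-a}\omega_0^{-1}+N^{-2a}\omega_0^{-2}\big)\to0 .
\]
By (\ref{div}) and (\ref{planch}), the part $|\omega|>\omega_0$ of (\ref{inv}) tends to zero.

For $|\omega|\le\omega_0$ write the integrand as $|\la R_\lambda^*g,\Sigma_\lambda R_\lambda f\ra|$. Let $\mu=N^{-a/4}$, and replace $R_\lambda f$ and $R_\lambda^*g$ by $F=(R_\lambda-R_\mu)f$ and $G=(R_\lambda^*-R_\mu^*)g$. By (\ref{energy}), (\ref{planch}) and the first claim of Proposition \ref{comp}, this changes the integral by $O((\omega_0/\mu)^{1/2})$. Since $L_0F=\lambda R_\lambda f-\mu R_\mu f$ and $|\lambda|\le\mu$,
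\[
[F]_{a/4,2}\le2\|\nabla R_\lambda f\|+2\|\nabla R_\mu f\|+2 .
\]
The square of the right side has bounded integral over $|\omega|\le\omega_0$. The same is true for $[G]^*_{a/4,2}$, so by Proposition \ref{comp} the remaining integral is $O(\varepsilon_N)$.
\end{proof}

\section{Scaling limits}\label{sec:lim}

We pass between $\Z$ and $\Z_N$ by finite speed of propagation. In the graphical construction, if $t\le cr$, the state of a site up to time $t$ is determined by the initial values and clocks within distance $r$, except on an event of probability $Ce^{-cr}$.

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $\lambda\downarrow0$ and $N=\lceil\lambda^{-2}\rceil$. On $\Z_N$ put $W=N^{-1/2}\sum_x\tau_xw$, and let $W_0$ be the same function for TASEP. The quantities $\lla w,e^{tL}w\rra$ on $\Z$ and $\la W,e^{tL}W\ra$ on $\Z_N$ are bounded uniformly in $t$, and differ by $O(e^{-cN})$ for $t\le cN$. Hence
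\begin{equation}\label{ring}
\lla w,(\lambda-L)^{-1}w\rra=\la W,(\lambda-L)^{-1}W\ra+o(1).
\end{equation}
For TASEP, (\ref{GK}), (\ref{GKL}), (\ref{tasep}) and (\ref{ring}) give $\la W_0,R_\lambda W_0\ra\sim c_0\lambda^{-1/3}$ for some $c_0>0$.

Take $F=R_\lambda W_0$ and $G=R_\lambda^*W_0$. Then $\|\nabla F\|^2\le2\la W_0,R_\lambda W_0\ra\le C\lambda^{-1/3}$ and $\|F\|_\infty\le CN$. Since $\|\nabla W_0\|\le C$, we also have $\|\nabla L_0F\|=\|\lambda\nabla F-\nabla W_0\|\le C$. So $[F]_{1/20,1}\le C\lambda^{-1/6}$, and likewise $[G]^*_{1/20,1}\le C\lambda^{-1/6}$. By (\ref{resid}) and Proposition \ref{comp},
\begin{equation}\label{W0}
\la W_0,(\lambda-L)^{-1}W_0\ra\sim c_0\lambda^{-1/3}.
\end{equation}

As in \cite{QV1}, the difference of the two currents does not matter. We have
\[
W-W_0=N^{-1/2}\sum_x\sum_zzp(z)\,\hat\eta_x(\hat\eta_{x+|z|}-\hat\eta_{x+1}),
\]
and the $x$th term is annihilated by $\Pi_x$. Thus $|\la W-W_0,H\ra|\le C\|\nabla H\|$ for all $H$. By (\ref{dir}), $W-W_0$ is bounded in the norm $\la f,(\lambda-L)^{-1}f\ra^{1/2}$ on real functions. So (\ref{W0}) holds with $W$ in place of $W_0$, and the Laplace transforms of $V$ and $V^{TASEP}$ are asymptotically equal.

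It remains to invert the transform. On $\Z_N$ the integral $\int_0^tW(\eta(s))ds$ has stationary increments, and its second moment tends to $V(t)/\chi$ as $N\to\infty$. Hence
\[
|V(t)^{1/2}-V(s)^{1/2}|\le V(|t-s|)^{1/2}\le C|t-s|^{2/3},
\]
where we used (\ref{upper}), and $V(t)\le Ct^2$ for $t\le1$. The functions $t\mapsto n^{-4/3}V(nt)$ are therefore locally equicontinuous and bounded by $Ct^{4/3}$. Each limit point as $n\to\infty$ has the same Laplace transform as $4m_2\chi^{2/3}t^{4/3}$, and so equals it. Now take $t=1$.
\end{proof}

For the other two theorems let $n\to\infty$ and $N=\lceil n^2\rceil$. For $\phi$ of compact support put
\[
Y_{\tau,\phi}(\eta)=n^{-1/3}\sum_x\phi\big(n^{-2/3}(x-\lfloor v\tau n\rfloor)\big)\hat\eta_x,\qquad\cY_\tau(\phi)=Y_{\tau,\phi}(\eta(\tau n)).
\]
The processes on $\Z$ and $\Z_N$ can be coupled so that any finite family of the $\cY_\tau(\phi)$ agree outside an event of negligible probability. If $\phi$ is smooth, then $\nabla Y_{\tau,\phi}(\eta,x)=a_x$ does not depend on $\eta$, with $\sum_xa_x=0$ and $\sum_xa_x^2\le Cn^{-4/3}$. So
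\begin{equation}\label{LY}
\|L_0Y_{\tau,\phi}\|=\Big\|\sum_xa_x\big(\eta_x(1-\eta_{x+1})-\chi\big)\Big\|\le Cn^{-2/3}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmS}]
For $\phi,\psi\in C_c^\infty(\R)$,
\[
E[\cY_1(\phi)\cY_0(\psi)]=E\int\psi(y)\,\phi\big(y+n^{-2/3}(X(n)-vn)\big)\,dy+o(1).
\]
By (\ref{LY}), Proposition \ref{semi} applies to a constant multiple of $Y_{1,\phi}$, with $a=1/4$. So the left side has the same limit as for TASEP. The functions $\int\psi(y)\phi(y+\cdot)dy$ are dense in $C_0(\R)$, and the theorem follows from the TASEP case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmH}]
We first compare the density fields. Let $\tau_1\le\dots\le\tau_m$, let $\phi_j\in C_c^\infty(\R)$ be real, and put $f_j=\exp(iY_{\tau_j,\phi_j})$. Then $\sum_x|\nabla f_j(\eta,x)|^2\le Cn^{-4/3}$ for every $\eta$. By (\ref{LY}) and Taylor's formula, $\|L_0f_j\|\le Cn^{-2/3}$. Define
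\[
H_m=f_m,\qquad H_j=f_j\,e^{(\tau_{j+1}-\tau_j)nL_0}H_{j+1}.
\]
We have $\|H_j\|_\infty\le1$. The product rule $L_0(fH)=fL_0H+HL_0f+\sum_x\nabla f\,\nabla H$, together with (\ref{dir}), gives $\|L_0H_j\|\le Cn^{-2/3}$ by induction. By Proposition \ref{semi} we may replace $L_0$ by $L$ in the semigroups one at a time, with an error $o(1)$ in $L^2$. Hence
\begin{equation}\label{fields}
E\,e^{i\sum_j\cY_{\tau_j}(\phi_j)}-E^{TASEP}e^{i\sum_j\cY_{\tau_j}(\phi_j)}\to0 .
\end{equation}
Since $E\,\cY_\tau(\phi)^2\to\int\phi^2$, this extends to piecewise linear $\phi_j$ of compact support, with jumps allowed.

Now let $t=\tau n$ and $U(x)=\bar h_t(\lfloor vt\rfloor+x)-\bar h_0(x)$. This sequence is stationary, and it is ergodic because it is a factor of the initial values and the clocks. So its spectral measure has no atom at zero. Its increments $2(\eta_x(0)-\eta_{\lfloor vt\rfloor+x}(t))$ have spectral density $8\chi E[1-\cos k(X(t)-\lfloor vt\rfloor)]$ with respect to $dk/2\pi$. Divide by $2(1-\cos k)$ and use (\ref{upper}). This shows that $U$ has spectral density at most $4\chi E(X(t)-\lfloor vt\rfloor)^2\le Cn^{4/3}$. Thus the average $\bar U$ of $U(x)$ over $1\le x\le An^{2/3}$ satisfies
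\[
E(n^{-1/3}\bar U)^2\le C/A .
\]
On the other hand, $\mathfrak h_n(\tau,y)-n^{-1/3}\bar U$ involves only height differences at time $t$ and at time $0$. Up to $o(1)$ in $L^2$ it equals $\cY_\tau(\phi)+\cY_0(\psi)$, where $\phi,\psi$ are piecewise linear, have compact support, and depend only on $A$, $y$ and $\rho$. Apply (\ref{fields}) and then let $A\to\infty$.
\end{proof}

\section{A queue that commutes with TASEP}\label{sec:queue}

The rest of the paper proves Proposition \ref{orth}, and concerns TASEP only. Fix $\alpha$ and $K$, and put
\begin{equation}
\ell=\lfloor N^{\alpha/10}\rfloor,\qquad\delta=\ell^{-1/2},\qquad\Lambda=\lceil\ell\log^2N\rceil .
\end{equation}
Regard the particles of $\eta$ as arrivals to a queue, with time running from left to right. The services are given by an independent configuration $s$ with law $\pi_{\rho+\delta}$. If $|s|>|\eta|$, the recursion
\begin{equation}\label{lindley}
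Q_y=(Q_{y-1}+\eta_y-s_y)^+
\end{equation}
has exactly one solution on $\Z_N$, because its iterate over one period has the form $q\mapsto\max(q+|\eta|-|s|,q_0)$. The departures $d=d(\eta,s)$ are then $d_y=Q_{y-1}+\eta_y-Q_y$. If $|s|\le|\eta|$ we set $d=\eta$. In both cases let $\hat s=\eta+s-d$. Define
\[
TH(\eta)=E_s\,H(d(\eta,s)),
\]
where $E_s$ is the expectation over $s$.

Suppose that $|s|>|\eta|$. The service at $y$ is {\it unused} if $s_y=1$ and $d_y=0$. At such a site $Q_{y-1}=Q_y=0$, $\eta_y=0$ and $\hat s_y=1$. At all other sites $d_y=s_y$ and $\hat s_y=\eta_y$. An additional customer raises the queue by one until the next unused service, and departs there.

Let $\Omega$ be the event that $s(I)\ge\eta(I)+2$ for all intervals $I$ of length $\Lambda$. By Hoeffding's inequality $P(\Omega^c)$ is negligible. On $\Omega$ we have $|s|\ge|\eta|+2$, and every interval of length $\Lambda$ contains an unused service. To see the latter, extend $s-\eta$ periodically to $\Z$ and note that the unused services are the points where the running maximum of its partial sums increases.

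The first part of the next lemma is Burke's theorem. The second is the mechanism behind the queueing construction of the stationary multi-type TASEP \cite{An,FM}. We include the short proofs.

\begin{lemma}\label{lemT}
1. The pair $(d,\hat s)$ has law $\pi_\rho\otimes\pi_{\rho+\delta}$. The operator $T$ is a contraction, and $T^*$ is obtained from $T$ by reflecting space.

\noindent 2. $TL_0^*=L_0^*T$.

\noindent 3. $\|U\|^2-\|T^*U\|^2\le C\Lambda^3\|\nabla U\|^2+4NP(\Omega^c)\|U\|_\infty^2$ for all $U$.
\end{lemma}

\begin{proof}
1. On $\{|s|>|\eta|\}$ we have $|d|=|\eta|$, $|\hat s|=|s|$ and $Q_{y-1}=(Q_y+d_y-\hat s_y)^+$. So the queue run from right to left, with arrivals $d$ and services $\hat s$, has departures $\eta$. Thus $(\eta,s)\mapsto(d,\hat s)$ is a bijection which preserves both particle numbers, and its inverse is its mirror image.

2. Let $\sigma_x$ turn a pair $01$ at $(x,x+1)$ into $10$ and do nothing otherwise, so that $L_0^*H=\sum_x(H\circ\sigma_x-H)$. We claim that for $|s|>|\eta|$
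\begin{equation}\label{bells}
\sigma_xd(\eta,s)=\begin{cases}d(\sigma_x\eta,s^x)&\text{if }s_{x+1}=1,\\ d(\sigma_{x+1}\eta,s)&\text{if }s_{x+1}=0.\end{cases}
\end{equation}
In the first case, start both queues from the same $Q_{x-1}$. Both have $\min(Q_{x-1}+\eta_x+\eta_{x+1},s_x+1)$ departures in $\{x,x+1\}$, and for $(\sigma_x\eta,s^x)$ these lie as far left as possible. The values of $Q_{x+1}$ agree, so by uniqueness in (\ref{lindley}) nothing else changes. In the second case $d_{x+1}=0$, and moving an arrival from $x+2$ to $x+1$ has no effect on the departures. So both sides equal $d(\eta,s)$.

Apply $H$ to (\ref{bells}), sum over $x$, and average over $s$ with $|s|$ fixed. We obtain the average of $\sum_yH(d(\sigma_y\eta,s))$: the first case supplies the terms with $s_y=1$ and the second those with $s_y=0$. For $|s|\le|\eta|$ the same identity is trivial.

3. By reflection it is enough to treat $T$. By the Efron--Stein inequality,
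\[
\|U\|^2-\|TU\|^2=E\Var_sU(d)\le\sum_yE\big[s_y\,|U(d(\eta,s-\one_y))-U(d)|^2\big].
\]
On $\Omega$, removing the service at $y$ either leaves $d$ unchanged or replaces it by $d^{y,y+k}$ with $1\le k\le\Lambda$. Now $d$ has law $\pi_\rho$, and the usual moving particle estimate gives $\sum_yE|U(d^{y,y+k})-U(d)|^2\le Ck^2\|\nabla U\|^2$. Sum over $k$.
\end{proof}

It follows that a slowly varying function is almost in the image of $T$, with a preimage of comparable energy.

\begin{lemma}\label{lemapprox}
If $[G]^*_{\alpha,K}\le1$ and $N$ is large, there is a function $H$ with $\|\nabla(G-TH)\|\le N^{-\alpha/4}$ and
\begin{equation}\label{Hbounds}
\|\nabla H\|\le2,\qquad\|H\|_\infty\le N^{K+3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu=N^{-\alpha}$ and $U=G-\mu^{-1}L_0^*G$. Then $G=\mu R_\mu^*U$, $\|\nabla U\|\le1$ and $\|U\|_\infty\le N^{K+3}$. Set $H=\mu R_\mu^*T^*U$, so that $\|H\|_\infty\le N^{K+3}$. By part 3 of Lemma \ref{lemT},
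\[
\Delta:=\mu\la U,(1-TT^*)U\ra\le C\mu\Lambda^3\le N^{-\alpha/2}.
\]
By part 2, $G-TH=\mu R_\mu^*(1-TT^*)U$. Since $0\le1-TT^*\le1$, (\ref{energy}) gives $\|\nabla(G-TH)\|^2\le\Delta$. Using part 2 again, with (\ref{dir}) and $-L_0^*H=\mu(T^*U-H)$,
\begin{align*}
\|\nabla H\|^2-\|\nabla TH\|^2&=2\mu\re\la H,(1-T^*T)(T^*U-H)\ra\\
&\le\tfrac12\mu\la T^*U,(1-T^*T)T^*U\ra\le\Delta .
\end{align*}
Here we completed the square, and then used $T(1-T^*T)T^*\le1-TT^*$. As $\|\nabla TH\|\le1+N^{-\alpha/4}$, we get $\|\nabla H\|\le2$.
\end{proof}

\section{Orthogonality of gradients}\label{sec:orth}

Let $H$ satisfy (\ref{Hbounds}). We begin by computing $\nabla TH$. For $(\eta,x)\in\cX$, passing from $\eta$ to $\eta^x$ delays one arrival by one step. If $Q_x>0$ this does not affect the departures. If $Q_x=0$, the customer loses the service at $x$, and the departure at $x$ moves to the next unused service. Let $E_{x,k}$ be the event that $(\eta,x)\in\cX$, $|s|>|\eta|$, $Q_x=0$, and the first unused service after $x$ is at $x+k$. For $m=1,2,4,\dots$ with $m\le\Lambda$, write $k\sim m$ if $m\le k<2m$ and $k\le\Lambda$. Define the forms
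\begin{align*}
g_m(\eta,x)&=\sum_{k\sim m}E_s\big[\one_{E_{x,k}}\big(H(d^{x,x+k})-H(d)\big)\big],\\
\cE_m(\eta,x)&=\sum_{k\sim m}k^{-1}E_s\big[\one_{E_{x,k}}|H(d^{x,x+k})-H(d)|^2\big].
\end{align*}
The cases not covered lie in $\Omega^c$, so $\nabla TH-\sum_mg_m$ has negligible norm.

Write $I_n^-=(x-n,x]$ and $I_n^+=(x,x+n]$, and let
\[
q_m(\eta,x)=P_s\big(\eta(I_n^-)\le s(I_n^-)\text{ for }n\le\ell,\quad\eta(I_n^+)\ge s(I_n^+)\text{ for }n<m\big).
\]
The event here contains the disjoint events $E_{x,k}$, $k\ge m$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|g_m|^2\le2m\,q_m\,\cE_m .
\end{equation}

We will estimate $\cE_m$ in the variables $(d,\hat s)$. Let $Y$ be the walk with increments $Y(y)-Y(y-1)=\hat s_y-d_y$. On $E_{x,k}$ we have $Y(y)-Y(x)\ge Q_y\ge0$ for $y\ge x$, and both inequalities are equalities at $y=x+k-1$. Thus
\[
E_{x,k}\subset\hat E_{x,k}:=\Big\{Y(x)=Y(x+k-1)=\min_{[x,x+2\Lambda]}Y\Big\}.
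\]

\begin{lemma}\label{lemarea}
We have
\[
\sum_x\sum_{k\le\Lambda}k^{-1}E\big[\one_{\hat E_{x,k}}|H(d^{x,x+k})-H(d)|^2\big]\le C\log^4N .
\]
In particular $\la1,\cE_m\ra\le C\log^4N$.
\end{lemma}

\begin{proof}
Go from $d$ to $d^{x,x+k}$ by $2k-1$ nearest neighbor exchanges, carrying the value at $x$ to the right and then the value from $x+k$ to the left. Each bond $(z,z+1)$ with $x\le z<x+k$ is used at most twice. So $k^{-1}|H(d^{x,x+k})-H(d)|^2$ is at most twice the sum of the terms $|H(\zeta^z)-H(\zeta)|^2$ along the path. Each intermediate configuration $\zeta$ is a fixed permutation of $d$, so $(\zeta,\hat s)$ has law $\pi_\rho\otimes\pi_{\rho+\delta}$. Moreover $|\zeta([x,y])-d([x,y])|\le1$ for all $y$.

Let $Y'$ be the walk with increments $\hat s_y-\zeta_y$. Call a pair $(x,x')$ {\it admissible} for $(\zeta,\hat s,z)$ if $z-\Lambda\le x\le z\le x'\le z+\Lambda$ and
\[
\max\big(Y'(x),Y'(x')\big)\le\min_{[x,z+\Lambda]}Y'+2 .
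\]
On $\hat E_{x,k}$ the pair $(x,x+k-1)$ is admissible. Changing variables from $d$ to $\zeta$ in each term, we bound the sum in the lemma by
\[
4\sum_zE\big[\nu_z\,|H(\zeta^z)-H(\zeta)|^2\big],
\]
where $\nu_z$ is the number of admissible pairs. By (\ref{Hbounds}) it is enough to show that $P(\nu_z>\log^4N)$ is negligible.

Let $(x_0,x_0')$ be an admissible pair with $x_0$ minimal. Then $Y'\ge Y'(x_0)-2$ on $[x_0,z+\Lambda]$. For any admissible $(x,x')$, both $Y'(x)$ and $Y'(x')$ are at most $Y'(x_0')+2\le Y'(x_0)+4$. So $x$ and $x'$ are among the times at which the walk, started at $x_0$, visits $[Y'(x_0)-2,Y'(x_0)+4]$ before first going below this interval. For a deterministic starting time the number of such visits has an exponential tail, since seven down steps after a visit end the count. A union bound over $x_0$ finishes the proof.
\end{proof}

Exchanging particles and holes turns $L_0$ into $L_0^*$ and $\rho$ into $1-\rho$. It acts on $\cX$ by $(\eta,x)\mapsto(1-\eta^x,x)$, which changes distances by at most $2$. Transporting the construction at density $1-\rho$, we get an operator $\check T$ which commutes with $L_0$. For a function $\check H$ satisfying (\ref{Hbounds}) we get forms $\check g_m,\check\cE_m,\check q_m$ with the same properties as above. Explicitly, with $s'$ of law $\pi_{\rho-\delta}$,
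\[
\check q_m(\eta,x)=P_{s'}\big(\eta^x(I_n^-)\ge s'(I_n^-)\text{ for }n\le\ell,\quad\eta^x(I_n^+)\le s'(I_n^+)\text{ for }n<m\big).
\]
The inequalities are opposite to those in $q_m$. The next lemma exploits this. Let $\check q_m^{(r)}(\eta,x)$ be the maximum of $\check q_m$ over the points within distance $r$ of $(\eta,x)$, and define $q_m^{(r)}$ similarly.

\begin{lemma}\label{lemcross}
There is $\epsilon=\epsilon(\alpha,K,\rho)\in(0,1/2]$ such that for integers $1\le r\le\ell^{1/5}$ and all dyadic $m,m'\le\Lambda$,
\[
\la\check q_{m'}^{(r)},\cE_m\ra+\la q_m^{(r)},\check\cE_{m'}\ra\le\Theta_{m,m'}:=\frac{Cr^2\log^6N}{\ell^{1/2+\epsilon}\,(m\wedge m')^{1/2}} .
\]
\end{lemma}

\begin{proof}
Put $u=r+3$, $m_0=m\wedge m'$ and $n_0=\lfloor(m_0-1)/2\rfloor$. By symmetry it is enough to bound $\la\check q_{m'}^{(r+2)},\cE_m\ra$. Shifting an interval by $j$ changes its particle number by at most $j$. Hence
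\[
\check q_{m'}^{(r+2)}(\eta,x)\le P_{s'}\big(s'(I_n^-)\le\eta(I_n^-)+u,\ n\le\ell\big)\,P_{s'}\big(\eta(I_n^+)\le s'(I_n^+)+u,\ n\le n_0\big).
\]
Suppose that $E_{x,k}$ occurs, with $k\sim m$. Then $\eta\le\hat s$ everywhere, $\eta=\hat s$ on $(x,x+k)$, and $\eta(I_n^-)-d(I_n^-)=Q_x-Q_{x-n}\le0$. So the product is at most $\psi^-\psi^+$, where
\begin{align*}
\psi^-&=P_{s'}\big(s'(I_n^-)\le\min\{\hat s(I_n^-),d(I_n^-)\}+u\ \text{ for }n\le\ell\big),\\
\psi^+&=P_{s'}\big(\hat s(I_n^+)\le s'(I_n^+)+u\ \text{ for }n\le n_0\big).
\end{align*}

Call $d$ {\it good} if $|d(I)-\rho|I||\le|I|^{1/2}\log N$ for all intervals $I$, and for all $x$
\begin{equation}\label{left}
E[\psi^-\mid d]\le Cu\,\ell^{-1/2-\epsilon}.
\end{equation}
By Hoeffding's inequality and Lemma \ref{lemwall} below, we can choose $\epsilon$ so that $d$ is good except with probability $N^{-2K-9}$. By (\ref{Hbounds}), the other $d$ contribute at most $N^{-1}$, which is less than $\Theta_{m,m'}$.

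We claim that for good $d$
\begin{equation}\label{right}
E[\psi^+\mid d,\hat E_{x,k}]\le Cu\,m_0^{-1/2}\log^2N .
\end{equation}
This is trivial unless $m_0>\log^4N$, which we now assume. Let $j=d(I_{k-1}^+)$. Given $d$ and $\hat E_{x,k}$, the restriction of $\hat s$ to $I_{k-1}^+$ is a uniform word with $j$ ones, conditioned to have partial sums at least those of $d$. The words with $j$ ones form a distributive lattice when ordered by their partial sums. The conditioning event is increasing and $\psi^+$ is decreasing. By the FKG inequality, dropping this conditioning can only increase the expectation of $\psi^+$.

Put $\bar\rho=j/(k-1)$. Since $d$ is good, $|\bar\rho-\rho|\le Cm_0^{-1/2}\log N=o(1)$. As $n_0\le(k-1)/2$, the local limit theorem for the binomial law shows that the first $n_0$ letters of the uniform word have density at most $C$ with respect to independent Bernoulli($\bar\rho$) variables. For such variables, $\hat s(I_n^+)-s'(I_n^+)$ is a random walk with drift $\bar\rho-\rho+\delta$. This drift is $O(m_0^{-1/2}\log N)$, because $m_0\le\Lambda$. Now (\ref{right}) follows from Lemma \ref{lemballot} below.

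Given $d$, the variable $\psi^-$ depends only on $\hat s$ in $(x-\ell,x]$, while $\psi^+$ and $\hat E_{x,k}$ depend only on $\hat s$ in $(x,x+2\Lambda]$. These two restrictions of $\hat s$ are independent. So (\ref{left}) and (\ref{right}) give, for good $d$,
\[
E\big[\one_{E_{x,k}}\,\check q_{m'}^{(r+2)}(\eta,x)\bigm|d\big]\le\frac{Cu^2\log^2N}{\ell^{1/2+\epsilon}\,m_0^{1/2}}\,P(\hat E_{x,k}\mid d).
\]
Multiply by $k^{-1}|H(d^{x,x+k})-H(d)|^2$, take expectations, sum over $x$ and $k\sim m$, and apply Lemma \ref{lemarea}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{orth}]
Let $\gamma=\alpha\epsilon/50$ and $r=\lfloor N^\gamma\rfloor$. We may assume that $\|\cB\|$, $[F]_{\alpha,K}$ and $[G]^*_{\alpha,K}$ are at most $1$. By Lemma \ref{lemapprox} and its particle-hole version, there are $H$ and $\check H$ satisfying (\ref{Hbounds}) with
\begin{equation}\label{split}
\la\nabla G,\cB\nabla F\ra=\sum_{m,m'}\la g_m,\cB\check g_{m'}\ra+O(N^{-\alpha/4}).
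\end{equation}

Fix $m$ and $m'$. By (\ref{CS}) and Lemma \ref{lemarea}, $\|g_m\|^2\le N$, and the restriction of $g_m$ to $\{q_m\le N^{-3}\}$ has squared norm at most $N^{-2}$. The same holds for $\check g_{m'}$. So, with an error $O(N^{-1/2})$, we may split $g_m$ and $\check g_{m'}$ into their restrictions to the sets
\[
\cX_i=\{2^{-i-1}<q_m\le2^{-i}\},\qquad\check\cX_j=\{2^{-j-1}<\check q_{m'}\le2^{-j}\},
\]
where $0\le i,j\le3\log_2N$.

Consider the term $(i,j)$. Since $\cB$ has range $r$, only the points of $\cX_i$ within distance $r$ of $\check\cX_j$ matter. At these points $\check q_{m'}^{(r)}\ge2^{-j-1}$. By (\ref{CS}) and Lemma \ref{lemcross}, the restriction of $g_m$ to them has squared norm at most
\[
2m\,2^{-i}\,2^{j+1}\la\check q_{m'}^{(r)},\cE_m\ra\le4m\,2^{j-i}\,\Theta_{m,m'} .
\]
In the same way, the relevant part of $\check g_{m'}$ has squared norm at most $4m'2^{i-j}\Theta_{m,m'}$. The term is therefore bounded by
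\[
4(mm')^{1/2}\Theta_{m,m'}\le Cr^2\Lambda^{1/2}\ell^{-1/2-\epsilon}\log^6N\le Cr^2\ell^{-\epsilon}\log^7N .
\]
There are $O(\log^4N)$ choices of $m,m',i,j$, and $r^2\ell^{-\epsilon}\le CN^{-3\gamma}$. So (\ref{split}) is $o(N^{-\gamma})$.
\end{proof}

\section{Random walk estimates}\label{sec:rw}

It remains to prove the two lemmas used for (\ref{left}) and (\ref{right}). The first is standard.

\begin{lemma}\label{lemballot}
Let $Z_n$ be a random walk from $0$ with steps in $\{-1,0,1\}$, where the steps $\pm1$ have probabilities $p_\pm\ge c$. For integers $u,n\ge1$,
\[
P\Big(\max_{i\le n}Z_i\le u\Big)\le Cu\,\big(n^{-1/2}+|p_+-p_-|\big).
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the hitting time of $u+1$. By the hitting time theorem, $P(\tau=i)=\frac{u+1}iP(Z_i=u+1)\le Cui^{-3/2}$. Also $P(\tau=\infty)=1-\min(1,p_+/p_-)^{u+1}\le Cu|p_+-p_-|$.
\end{proof}

The second says that an additional, frozen, random barrier improves the exponent $1/2$. The exceptional barriers have probability smaller than any prescribed power.

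\begin{lemma}\label{lemwall}
Let $d_i,\hat s_i,s_i'$, $i\ge1$, be independent Bernoulli variables with means $\rho$, $\rho+\delta$, $\rho-\delta$, where $\delta=\ell^{-1/2}$. Put $Z_n=\sum_{i\le n}(s_i'-d_i)$ and $\hat Z_n=\sum_{i\le n}(s_i'-\hat s_i)$. For every $A>0$ there is $\epsilon\in(0,1/2]$ such that, for $\ell$ large and each integer $1\le u\le\ell^{1/4}$,
\[
P\Big(\max_{n\le\ell}Z_n\le u,\ \max_{n\le\ell}\hat Z_n\le u\Bigm|d\Big)\le Cu\,\ell^{-1/2-\epsilon}
\]
outside a set of $d$ of probability $\ell^{-A}$.
\end{lemma}

\begin{proof}
Let $\cF$ be the $\sigma$-field generated by $d$ and $\hat Z$, and let $\Psi=P(\max_{n\le\ell}Z_n\le u\mid\cF)$. The probability in the lemma is at most
\[
\ell^{-\epsilon}P\Big(\max_{n\le\ell}\hat Z_n\le u\Big)+P(\Psi>\ell^{-\epsilon}\mid d).
\]
By Lemma \ref{lemballot} and Markov's inequality, it is enough to find $\epsilon$ with
\begin{equation}\label{goal}
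P(\Psi>\ell^{-\epsilon})\le\ell^{-A-1}.
\end{equation}

Let $J=\lfloor\log_4\ell\rfloor$. For $0\le j\le J$ put $z_j=2^{-j}Z_{4^j}$ and $\xi_j=z_j-z_{j-1}/2$, with $z_{-1}=0$. The $\xi_j$ depend on disjoint blocks of steps. They are independent, and remain so given $\cF$. Since $2^j\delta\le1$, Hoeffding's inequality gives $Ee^{|\xi_j|}\le C_0$. Also $\sum_j|z_j|\le2\sum_j|\xi_j|$. Let $\Omega_1$ be the event that $|z_j|>\beta$ for more than $J/8$ indices $j$. Then
\[
P(\Omega_1)\le C_0^{J+1}e^{-\beta J/16}\le\ell^{-A-3}
\]
if the constant $\beta$ is large enough. Fix such a $\beta$.

For $J/2+1<j\le J$ let $p_j=P(\xi_j>\beta+1\mid\cF)$. These variables are independent. We claim that for each $\theta>0$ there is $p_*>0$ such that $P(p_j<p_*)\le\theta$ for all these $j$, once $\ell$ is large. Indeed, given $\cF$, the variable $s_i'$ is known if $s_i'\ne\hat s_i$. The remaining $s_i'$ are independent Bernoulli variables, with a common mean bounded away from $0$ and $1$. With probability at least $1-\theta$, the $j$th block contains at least $c4^j$ of them and $|E[\xi_j\mid\cF]|\le2C_0/\theta$. On this event the central limit theorem gives a lower bound for $p_j$, which proves the claim.

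Let $\Omega_2\in\cF$ be the event that $p_j<p_*$ for more than $J/8$ of these indices. Then $P(\Omega_2)\le2^J\theta^{J/8}\le\ell^{-A-2}$ if $\theta$ is small enough.

Call $j\in(J/2+1,J]$ a {\it trial} if $p_j\ge p_*$ and $|z_{j-1}|\le\beta$. Say that it {\it succeeds} if $\xi_j>\beta+1$. In that case $z_j>1$, so $Z_{4^j}>2^j\ge\ell^{1/4}\ge u$. Whether $j$ is a trial is determined by $\cF$ and $\xi_0,\dots,\xi_{j-1}$, and given these a trial succeeds with probability at least $p_*$. Outside $\Omega_1\cup\Omega_2$ there are at least $J/4-1\ge J/5$ trials. Hence, outside $\Omega_2$,
\[
\Psi\le(1-p_*)^{J/5}+P(\Omega_1\mid\cF).
\]
The last term exceeds $\ell^{-1}$ with probability at most $\ell^{-A-2}$. This proves (\ref{goal}) for $\epsilon$ small enough.
\end{proof}

\end{document}
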